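# Computing the homology of every semialgebraic set in time $(qD)^{n^{O(\log n)}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes all integral homology groups of a semialgebraic subset of $\mathbb R^n$, defined by an arbitrary Boolean formula in $q$ polynomials of degree at most $D$, with $(2qD)^{n^{O(\log n)}}$ operations times the length of the formula. The bound holds for every input and involves no condition number. The best previous bound valid for all inputs was doubly exponential in $n$.

## 1. Introduction

Let $P=(P_1,\dots,P_q)$ be real polynomials in $n\ge2$ variables, with maximum degree $D\ge1$ and $N$ coefficients in total (dense encoding). Let $\Phi$ be a Boolean formula in their signs and $W(P,\Phi)\subseteq\mathbb R^n$ the set it defines. Put $\operatorname{size}(P,\Phi)=N+\operatorname{size}(\Phi)$. Cost means the number of arithmetic operations and comparisons in $\mathbb R$.

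### Previous results

**All inputs.** Cylindrical algebraic decomposition (Collins [12], Schwartz–Sharir [18]) computes the homology with cost $(qD)^{2^{O(n)}}$. To my knowledge, no better general bound was known, even for the Betti numbers and even for $D=2$. See the accounts in [3, 4].

**Most inputs.** Extending [10], Bürgisser, Cucker and Tonelli-Cueto [11, Theorem 1.1] gave a numerical algorithm whose cost is at most

- (i) $\operatorname{size}(\Phi)\,q^{O(n)}(nD\kappa)^{O(n^2)}$, where $\kappa\in[1,\infty]$ is a condition number of $P$;
- (ii) $\operatorname{size}(\Phi)\,q^{O(n)}(nD)^{O(n^3)}$, with probability at least $1-(nqD)^{-n}$;
- (iii) $2^{O(\operatorname{size}(P,\Phi)^{1+2/D})}$, with probability at least $1-2^{-\operatorname{size}(P,\Phi)}$.

Here a random $P$ is uniform on the Weyl unit sphere. The algorithm does not halt when $\kappa=\infty$. Its hybrid version [11, §5] has a doubly exponential worst-case bound.

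**Low degrees.** The homology in degrees at most $\ell$ can be computed with cost $(qD)^{n^{O(\ell)}}$. This is due to Basu, Pollack and Roy [6] and Basu [1] for Betti numbers, and to Basu and Karisani [3] over $\mathbb Z$. Basu and Percival [4] compute cycles generating $H_1$ of a closed set, over a field, in singly exponential time.

### New results

**Theorem 1.** A deterministic algorithm computes, for every $(P,\Phi)$, all Betti numbers and torsion coefficients of $W(P,\Phi)$ with cost
$$\operatorname{size}(\Phi)\,(2qD)^{n^{O(\log n)}}.$$
For integer coefficients of at most $\tau$ bits, the bit cost is $(\tau\operatorname{size}(\Phi))^{O(1)}(2qD)^{n^{O(\log n)}}$.

Thus the worst-case exponent drops from $2^{O(n)}$ to $2^{O(\log^2n)}$. This also improves the exponent $n^{O(\ell)}$ whenever $\ell/\log n\to\infty$.

The geometric content is the next theorem. A formula has *complexity* at most $\delta$, where $\delta\ge2$, if its length and the degrees of its polynomials are at most $\delta$.

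**Theorem 2.** Let $X\subseteq[-1,1]^n$ be compact and given by a quantifier-free formula of complexity $\delta$. With cost $\delta^{n^{O(\log n)}}$ one can compute, for $0\le k\le n$, compact semialgebraic sets $Y_k,Y'_{k+1}\subseteq X$, of dimensions at most $k$ and $k+1$, such that:

1. every class in $H_k(X;\mathbb Z)$ is represented by a cycle in $Y_k$;
2. every $k$-cycle in $Y_k$ that bounds in $X$ bounds a chain in $Y'_{k+1}$.

**Corollary 3.** A single algorithm satisfies (i), (ii), (iii) and the cost bound of Theorem 1. If $D\ge C\log n$, for a suitable absolute constant $C$, it satisfies the bound in (iii) on every input.

The algorithm uses exact arithmetic, and no claim of numerical stability is made. A singly exponential worst-case bound remains open.

### Method

We project $X$ onto half of its coordinates and recurse on the fibres and on the base. A doubly exponential bound would result if the recursion on the base had to respect the complicated partition produced by the recursion on the fibres. Proposition 13 shows that it need only respect a partition computed directly from $X$. The remaining complexity is absorbed into chain operators, and only polynomially many of these are composed at each of the $O(\log n)$ levels. The operators are never computed. We only compute sets containing the supports of the chains they produce.

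Halving the dimension is an idea from roadmap algorithms [7, 17]. Homological perturbation for fibrations goes back to [9] and underlies effective homology [16]. Lemmas 7 and 8 are variants of results and techniques of Basu–Vorobjov [8] and Basu [2].

## 2. Geometric algorithms

All sets are semialgebraic. We put $I=[-1,1]$ and write $\pi$ for any projection that forgets the last coordinates. A *sign set* of a family of polynomials is a nonempty set obtained by prescribing all their signs.

A procedure is *singly exponential* (SE) if, on at most $\delta$ formulas of complexity $\delta$ in $\nu$ variables, its cost and the complexity of its output are $\delta^{\nu^{O(1)}}$. On integer inputs, bit lengths must grow by at most a factor of the same form. We use four known SE procedures.

- **(A1)** Quantifier elimination for a bounded number of quantifier blocks [5, Ch. 14].
- **(A2)** Listing sign sets, describing a point of a nonempty set, and describing connected components [5, Chs. 13, 16].
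- **(A3)** One step of cylindrical decomposition [5, Ch. 5]. From a family in $\mathbb R[t,y]$, with $y$ a single variable, it computes a family in $\mathbb R[t]$. Over any connected set on which the latter has constant signs, the roots in $y$ form disjoint continuous graphs. The given polynomials have constant signs on these graphs and on the bands between them.
- **(A4)** Covering a bounded real algebraic set $Z$ by sets whose inclusions into $Z$ are semialgebraically null-homotopic. These sets are the bases of the parametrized paths of [6, §4, Algorithm 1 in the arXiv version].

As usual in [5, 6], these procedures remain SE for coefficients in $\mathbb R[\rho]$, with $\rho$ infinitely large.

A statement holds *for $\varepsilon_1\ll\dots\ll\varepsilon_l\ll1$* if it holds for all positive values with $\varepsilon_l$ small enough, $\varepsilon_{l-1}$ small enough in terms of $\varepsilon_l$, and so on.

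**Lemma 4.** Let $R(t,\varepsilon_1,\dots,\varepsilon_l)$ be a polynomial of degree less than $\mu$ in $\varepsilon$. Suppose its coefficients with respect to $\varepsilon$ have constant signs on a compact set $U$. For small $\eta>0$, the sign of $R$ is constant on $U\times\Omega_\eta$, where
$$\Omega_\eta=\{\varepsilon:\ 0<\varepsilon_l\le\eta,\quad 0<\varepsilon_j\le\varepsilon_{j+1}^{\mu}\ \ (j<l)\}.$$
It is the sign of the lexicographically first nonzero coefficient, or zero if there is none.

*Proof.* On $\Omega_\eta$, with $\eta\le1$, the ratio of a lexicographically later monomial to an earlier one is at most $\eta$. ∎

### Words

An *alphabet* is a finite collection of finite partitions of cubes $I^j$, $j\le n$, into locally closed sets. The parts are its *letters*. We allow three *moves* on a compact set $Y\subseteq I^j$, always staying among $I^0,\dots,I^n$.

| Move | Result | Shift |
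|---|---|---|
| projection | $\pi(Y)\subseteq I^{j-1}$ | $0$ |
| cylinder | $Y\times I\subseteq I^{j+1}$ | $+1$ |
| frontier along a letter $T\subseteq I^j$ | $\operatorname{fr}_T(Y)=\overline{Y\cap T}\setminus T$ | $-1$ |

A *word* is a sequence of moves, and its shift is the sum of their shifts. Words preserve compactness and inclusions, and commute with finite unions. A word of shift $k$ sends $Y$ to a set of dimension at most $\dim Y+k$.

Let $\Gamma^c_k(Y)$ be the union of the results of all words of length at most $c$ and shift $k$ that end in a given cube. That cube will be clear from the context.

**Lemma 5.** Suppose there are at most $\delta$ letters, each of complexity at most $\delta$. Quantifier-free formulas for the results of all words of length at most $c$, applied to the point $I^0$, can be computed with cost $\delta^{(cn)^{O(1)}}$.

*Proof.* Write $Y^\eta$ for the set of points within distance at most $\eta$ of a point of $Y$. For the result $Y$ of a word, we construct a family $Y_\varepsilon$, with $l\le2c$ parameters, such that for every $\eta>0$
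$$Y\subseteq Y_\varepsilon\subseteq Y^\eta\qquad\text{for }\varepsilon_1\ll\dots\ll\varepsilon_l\ll1. \tag{1}$$
Projections and cylinders are applied directly to $Y_\varepsilon$.

For $Y'=\operatorname{fr}_T(Y)$, put $B=\overline T\setminus T$ and $T_\alpha=\{x\in\overline T:\operatorname{dist}(x,B)\ge\alpha\}$. Both are compact. Append two parameters $\alpha\ll\beta$ and set
$$Y'_{\varepsilon,\alpha,\beta}=B\cap(Y_\varepsilon\cap T_\alpha)^\beta .$$
Given $\eta$, compactness gives the following inclusions for all small $\beta$, then all small $\alpha$, then all small $\eta'$:
$$B\cap(\overline{Y\cap T})^{2\beta}\subseteq(Y')^\eta,\qquad
\overline{Y\cap T}\subseteq(Y\cap T_\alpha)^\beta,\qquad
Y^{\eta'}\cap T_\alpha\subseteq(Y\cap T_\alpha)^\beta .$$
Together with (1) for $Y$ and $\eta'$, they give (1) for $Y'$ and $\eta$.

Describe the sets $B$ and $T_\alpha$ without quantifiers by (A1). Then $Y_\varepsilon$ is defined by an existential formula in $O(cn)$ variables. Eliminate its single quantifier block. By (1), $x\in Y$ if and only if $x\in Y_\varepsilon$ for $\varepsilon_1\ll\dots\ll\varepsilon_l\ll1$. By Lemma 4, this is a Boolean condition on the signs of the coefficients with respect to $\varepsilon$. Finally, there are at most $(\delta+3)^c$ words. ∎

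### Trivializing partitions

A partition of $I^m$ is *layered* if there are compact sets $I^m=X_0\supseteq\dots\supseteq X_{m+1}=\emptyset$ such that its parts are the connected components of the sets $X_l\setminus X_{l+1}$. We call $l$ the layer of such a part $T$. Then $T$ is locally closed, and $\overline T\setminus T$ lies in later layers.

**Lemma 6.** An SE procedure computes a layered partition of $I^m$ on whose parts given polynomials have constant signs.

*Proof.* Put $X_{l+1}=\bigcup_T\operatorname{fr}_T(X_l)$, where $T$ runs over the sign sets intersected with $I^m$. The dimension drops at each step, so $X_{m+1}=\emptyset$. The sets $T\cap(X_l\setminus X_{l+1})$ are closed in $X_l\setminus X_{l+1}$ and partition it, so they are also open in it. Compute the $X_l$ by Lemma 5 with $c\le2m+1$, and the components by (A2). ∎

For a locally closed $S\subseteq I^b$ and $m<b$, consider the complex of sheaves $R\pi_!\mathbb Z_S$ on $\mathbb R^m$. Its stalk cohomology at $t$ is $H_c^*(S_t)$, where $S_t$ is the fibre over $t$.

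**Lemma 7.** Given finitely many locally closed $S\subseteq I^b$, an SE procedure computes a family $\mathcal Q\subset\mathbb R[t_1,\dots,t_m]$ such that each $R\pi_!\mathbb Z_S$ has locally constant cohomology on each sign set of $\mathcal Q$.

*Proof.* Local constancy of cohomology passes to direct summands and to the third term of a distinguished triangle. Filtering $S$ by the number of defining polynomials that vanish, we reduce to sign sets. A sign set is open and closed in $\{u=0,\ v\ne0\}$, where $u$ is the sum of squares of the vanishing polynomials and $v$ is the product of the others. It therefore suffices to treat
$$Z=\{F=0\},\qquad F=u+(wv-1)^2, \tag{2}$$
where $w$ is a new variable. Write $y$ for all fibre variables, including $w$.

Let $\mathcal B$ be the set of $(t,\varepsilon_1,\varepsilon_2)$, with $\varepsilon_2>0$, such that $\varepsilon_1$ is a critical value of $F(t,\cdot)$ or of its restriction to the sphere $\varepsilon_2|y|^2=1$. Describe $\mathcal B$ without quantifiers. Put into $\mathcal Q$ the coefficients, with respect to $\varepsilon$, of all polynomials in this description.

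Let $U$ be a compact neighbourhood of a point within a sign set of $\mathcal Q$. By Lemma 4, for small $\eta$ the set $U\times\Omega_\eta$ is contained in $\mathcal B$ or disjoint from it. By Sard's theorem it is disjoint.

Put $V_t(\varepsilon)=\{y:F(t,y)\le\varepsilon_1,\ \varepsilon_2|y|^2<1\}$. We apply Ehresmann's theorem for manifolds with corners. For fixed $\varepsilon\in\Omega_\eta$, these sets form a locally trivial family over $U$. When $\varepsilon_1$ decreases within $\Omega_\eta$, the part removed is a product with a half-open interval. The same holds for the part added when $\varepsilon_2$ decreases within $\Omega_\eta$. Such products have $H_c^*=0$.

Let first $\varepsilon_1$ and then $\varepsilon_2$ tend to zero. By continuity of $H_c^*$, the natural maps
$$H_c^*(V_t(\varepsilon_1,\varepsilon_2))\longrightarrow H_c^*(V_t(0,\varepsilon_2))\longrightarrow H_c^*(Z_t)$$
are isomorphisms for all $t\in U$ and $\varepsilon\in\Omega_\eta$. For fixed $\varepsilon$, they are the stalks of sheaf morphisms over $U$, and the first sheaf is locally constant. ∎

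A partition of $I^m$ *trivializes* $S$ if the restriction of $R\pi_!\mathbb Z_S$ to each part is isomorphic, in the derived category, to a constant complex.

**Lemma 8.** Given finitely many locally closed $S\subseteq I^b$, an SE procedure computes a layered partition of $I^m$ that trivializes all of them.

*Proof.* Let $T'$ be a sign set of the family $\mathcal Q$ of Lemma 7. Form the polynomials $v(t)$ and $F(t,w)$ of (2) for $T'$. Apply (A4) to
$$Z_\rho=\{(t,w,z):F(t,w)=0,\ |t|^2+w^2+z^2=\rho^2\},$$
with $\rho$ infinitely large. By the transfer principle, the resulting formulas give a cover of $Z_\rho$ with null-homotopic inclusions for all large real $\rho$.

A point $t\in T'$ lifts to $Z_\rho$, for large $\rho$, by taking $w=1/v(t)$ and $z>0$. Express membership of this lift in each covering set by a quantifier-free formula in $(t,\rho)$. Add the coefficients with respect to $\rho$ to $\mathcal Q$. Do this for every $T'$, and then apply Lemma 6.

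Let $T\subseteq T'$ be a resulting part. Like every semialgebraic set, it deformation retracts onto a compact subset $U$. By Lemma 4, applied to $1/\rho$, the lift of $U$ lies in one covering set for large $\rho$. Projecting the null-homotopy shows that $U\to T'$ is null-homotopic, because $T'$ is open and closed in $\{u=0,v\ne0\}$. Hence $T\to T'$ is null-homotopic.

Homotopic maps give isomorphic pullbacks of a complex with locally constant cohomology [15, §2.7]. So the complex is constant on $T$. ∎

## 3. Chains, operators and models

For a locally closed $S\subseteq I^b$, let $C(S)$ be its complex of semialgebraic chains (see [15, §9.2] for the subanalytic version). A $k$-chain is a finite integer combination of oriented $k$-dimensional cells in $S$, modulo subdivision and sets of smaller dimension.

We write $|\sigma|$ for the support of $\sigma$, closed in $I^b$, and $1_U\sigma$ for the part of $\sigma$ lying in, or over, a set $U$. The boundary in $C(S)$ is the part of the usual boundary that lies in $S$. The groups $C_k(S)$ are torsion-free. Proper continuous semialgebraic maps induce chain maps. The homology of $C(S)$ is the Borel–Moore homology $H^{BM}_*(S)$, which is ordinary homology when $S$ is compact.

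Fix an alphabet. A *module over $I^a$* is a finite direct sum of shifted complexes $C(S)\otimes\mathbb Z[j]$, where $S\subseteq I^b$ and $a\le b\le n$. We always write $\partial$ for the summandwise boundary. An *operator* is a homogeneous additive map between modules. Commutators are graded. An operator $f$

- is *local* if $\pi|f\sigma|\subseteq\pi|\sigma|$ in $I^a$ for all $\sigma$;
- has *depth* at most $c$ if each component $f'$ between two summands satisfies $|f'\sigma|\subseteq\Gamma^c_j(|\sigma|)$ for all $\sigma$, where $j$ is the amount by which $f'$ changes the dimension of chains;
- is *$c$-tame* if it is local and both $f$ and $[\partial,f]$ have depth at most $c$.

Sums, with any number of terms, preserve these bounds. Under composition the bounds add. If $f$ is $c$-tame, so is $[\partial,f]$. The boundary $\partial$ is local, but we have no bound on its depth.

If $T$ is a letter and $\sigma\in C(T)$, the part of the usual boundary of $\sigma$ outside $T$ lies in $\operatorname{fr}_T|\sigma|$. Apply this to $T$ and to the other parts of its partition. For a letter $T\subseteq I^a$ we obtain:
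$$\text{the inclusion }C(T)\to C(I^a)\text{ and the restriction }C(I^a)\to C(T)\text{ are 1-tame.} \tag{3}$$

Let $K$ be a module over $I^a$ with a differential $\nabla$. A *model of $K$ over $I^a$ of depth $c$* consists of

- a module $E$ whose summands are shifts of complexes $C(T)$, for letters $T\subseteq I^a$;
- a differential $\partial+A$ on $E$;
- chain maps $i:E\to K$ and $p:K\to E$, and an operator $h$ with $1-ip=[\nabla,h]$;

such that $A,i,p,h$ are local and have depth at most $c$.

If $\nabla=\partial$, these four operators are $2c$-tame. Indeed, their commutators with $\partial$ are $-A^2$, $iA$, $-Ap$ and $1-ip$.

The next lemma is the homological perturbation lemma, with depths recorded.

**Lemma 9.** Suppose each summand of $K$ has a model over $I^a$ of depth $c$. Let $\partial+A$ be a differential on $K$, with $A$ local of depth at most $c$. Suppose the summands carry integer weights taking at most $\ell$ values, and $A$ strictly raises weight. Then $(K,\partial+A)$ has a model of depth $2\ell c$.

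*Proof.* Let $(E,\nabla_E,i,p,h)$ be the direct sum of the given models. Since $h$ preserves weights, the sum $B=\sum_{j\ge0}(-1)^jA(hA)^j$ has fewer than $\ell$ nonzero terms. It satisfies
$$\partial B+B\partial+BipB=0.$$
To see this, multiply on the left by $1+Ah$ and on the right by $1+hA$, both invertible. The result is $[\partial,A]+A^2=0$.

This identity and $B=A-AhB=A-BhA$ show by substitution that
$$\nabla_E+pBi,\qquad i-hBi,\qquad p-pBh,\qquad h-hBh$$
form the required model. ∎

**Lemma 10.** Given finitely many locally closed $S\subseteq I^{a+1}$, an SE procedure computes an alphabet for which every $C(S)$ has a model over $I^a$ of depth $O(n)$.

*Proof.* Apply (A3), with $y\pm1$ among the polynomials, and then Lemma 6. We get a layered partition of $I^a$, and a partition of $I^{a+1}$ into graphs and bands over its parts $T$. The graphs and bands over $T$ are the components of the sign sets in $T\times I$, so (A2) describes them. Take these two partitions as the alphabet.

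For a graph $\gamma$ over $T$, projection is an isomorphism $C(\gamma)\to C(T)$. Its inverse sends $\sigma$ to a chain in $\operatorname{fr}_\beta(|\sigma|\times I)$, where $\beta$ is an adjacent band. This is a model of depth 2.

Let $\beta$ be a band with upper graph $\gamma$. Identify $\beta\cup\gamma$ with $T\times(0,1]$ over $T$. For a chain $\sigma$ in this set, let $h\sigma$ be the image of $(0,1]\times\sigma$ under the proper map $(\lambda,t,y)\mapsto(t,\lambda y)$. Then $h$ contracts $C(\beta\cup\gamma)$, and its values have no part in $\gamma$.

For $\sigma\in C(\beta)$, let $\partial'\sigma$ be the part of its boundary in $\gamma$. On $C(\beta)$ we obtain
$$1-h\partial'=[\partial,h].$$
Identify $C(\gamma)$ with $C(T)$. Up to the sign given by the parity of the dimension in $C(T)$, the maps $p=\partial'$ and $i=h|_{C(\gamma)}$ are chain maps between $C(\beta)$ and $C(T)\otimes\mathbb Z[1]$. The supports of their values are obtained by a frontier and a projection for $p$, by a cylinder for $i$, and by a projection and a cylinder for $h$. This is again a model of depth 2.

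As a graded group, $C(S)$ is the sum of the chain groups of the graphs and bands in $S$. Its boundary differs from the summandwise boundary by a local operator of depth 1. Give weight $2l$ to bands and $2l+1$ to graphs over layer $l$. That operator strictly raises weight, so Lemma 9 applies. ∎

## 4. Changing the partition of a model

In this section all modules are over $I^m$.

### The filtration by base dimension

Let $F_r$ consist of the elements $\sigma$ with $\dim\pi|\sigma|\le r$, and put $\operatorname{gr}_r=F_r/F_{r-1}$. Local operators preserve this filtration. For local $f,g$, write $f\equiv g$ if they induce the same map on $\operatorname{gr}$. The operators $\equiv0$ form an ideal in which any product of $m+1$ elements is zero.

On $\operatorname{gr}$, a local operator $f$ commutes with every $1_U$, $U\subseteq I^m$. Indeed, suppose $Z=\pi|\sigma|$ has dimension at most $r$. Then $(1-1_U)f1_U\sigma$ lies over the closure of $\overline{Z\cap U}\setminus U$, which has dimension less than $r$. The same holds with $U$ replaced by its complement.

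Write $d^1:H(\operatorname{gr}_r)\to H(\operatorname{gr}_{r-1})$ for the connecting map of a filtered complex.

**Lemma 11.** Let a layered partition $\mathcal T$ trivialize $S$. For $T\in\mathcal T$, put $H_T=H_*^{BM}(S_t)$ for some $t\in T$. There are isomorphisms
$$\theta:H(\operatorname{gr}_rC(S))\longrightarrow\bigoplus_{T\in\mathcal T}C_r(T)\otimes H_T$$
that commute with all $1_U$ and carry $1_Td^11_T$ to $\partial\otimes1$.

*Proof.* The complex $\operatorname{gr}_rC(S)$ splits over the parts. The homology of the summand for $T$ is the direct limit of the groups
$$H_*^{BM}\big(S\cap\pi^{-1}(Z\setminus Z')\big),$$
over closed subsets $Z'\subseteq Z$ of $T$ with $\dim Z\le r$ and $\dim Z'<r$. These groups and their connecting maps depend functorially on $R\pi_!\mathbb Z_S|_T$: apply $R\Gamma_c$ and take the derived dual. We may therefore replace the part of $S$ over $T$ by $T\times S_t$.

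The pairs for which $Z\setminus Z'$ is a topological disjoint union of open $r$-cells, each inside or outside a given $U$, are cofinal. The Künneth formula now gives the statement. ∎

### Pointwise choices

An *$r$-simplex* is the image of the interior of the standard $r$-simplex under a semialgebraic embedding of the closed simplex into $I^m$. We write $[s]$ for the chain of an oriented simplex $s$. A *face* of $s$ is any $(r-1)$-simplex $s'\subseteq\overline s\setminus s$. The boundary of $[s]$ has multiplicity $\pm1$ on every face.

A *symbol* $g$ on $T$ assigns a value $g(s)$ to certain simplices $s\subseteq T$, called *admissible*, subject to two conditions for every $r$:

- every $r$-simplex in $T$ can be subdivided, up to smaller dimension, into finitely many admissible $r$-simplices;
- an $r$-simplex inside an admissible $r$-simplex is admissible and has the same value.

The symbol is *$c$-tame* if $g(s')=g(s)$ whenever $s$ is admissible and $s'$ is an admissible face of $s$ disjoint from $\Gamma^c_{-1}(\overline s)$.

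Let $G,G'$ be finitely generated graded free abelian groups. A symbol whose values are homomorphisms $G\to G'$ of degree $j$ defines an operator $C(T)\otimes G\to C(T)\otimes G'$ by
$$[s]\otimes x\longmapsto(-1)^{j\dim s}[s]\otimes g(s)x.$$
We denote this operator by $g$ too.

**Lemma 12.**

1. Every local operator $C(T)\otimes G\to C(T)\otimes G'$ that preserves the dimension of chains comes from a symbol.
2. The operator of a symbol is $c$-tame if and only if the symbol is.
3. An arbitrary function of finitely many $c$-tame symbols is a $c$-tame symbol.

*Proof.* For (1), the image of $[s]\otimes x$ is supported in $\overline s$, so it has constant coefficients after subdividing $s$. Subdivide for all $x$ in a basis, and use that the operator commutes with all $1_U$.

For (2), the operator is local and has depth 0. Subdivide $(\overline s\setminus s)\cap T$ into admissible faces $s'$, each inside or outside $\Gamma^c_{-1}(\overline s)$. Then
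$$[\partial,g]([s]\otimes x)=\sum_{s'}\pm[s']\otimes\big(g(s)-g(s')\big)x.$$
Every chain is a combination of admissible simplices contained in its support, so both implications follow.

For (3), declare a simplex admissible when it is admissible for all the given symbols. ∎

### The main proposition

**Proposition 13.** Suppose the alphabet contains a layered partition $\mathcal T$ of $I^m$ that trivializes $S$. Suppose $K=C(S)$ has a model over $I^m$ of depth $c\ge1$. Then $K$ has a model $(E,\partial+A)$ over $I^m$ of depth $O(n^2c)$ such that

- every summand of $E$ is a shift of some $C(T)$ with $T\in\mathcal T$;
- the summands carry weights taking $O(n^2)$ values, and $A$ strictly raises weight.

All implied constants are absolute.

*Proof.* For a local operator $f$ between sums of shifted chain groups of subsets of $I^m$, write $f=f_0+f_1+\cdots$, where $f_j$ lowers the dimension of chains by $j$. Locality excludes components that raise it. Each $f_j$ consists of matrix blocks of $f$, so it is as tame as $f$. On such modules $\partial\equiv0$ and $f\equiv f_0$.

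**Step 1. The given model as a tame family of finite complexes.**

The module of the given model is a graded direct summand of $V=C(I^m)\otimes G$, where $G$ has one generator for each summand. Let $\iota$ be the inclusion and $\varrho$ the restriction. Replace $i$, $p$, $A$ by $i\varrho$, $\iota p$, $\iota([\partial,\varrho]+A\varrho)$. By (3), the new operators are $O(c)$-tame. They satisfy
$$\partial i=i(\partial+A),\qquad 1-ip=[\partial,h],\qquad A^2\equiv0,\qquad p\partial\equiv Ap. \tag{4}$$

Put $d=A_0$ and $e=(pi)_0$. Fix $T\in\mathcal T$. By Lemma 12, $d$ and $e$ are given on $T$ by $O(c)$-tame symbols. By (4), $(G,d(s))$ is a complex and $e(s)$ is a chain endomorphism. It is idempotent up to homotopy, because $e-e^2\equiv[d,phi]$.

Let $s$ be an admissible $r$-simplex and $x\in\ker d(s)$. Then $i([s]\otimes x)$ is a cycle in $\operatorname{gr}_rK$. After subdividing $s$, its class is mapped by $\theta$ to
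$$[s]\otimes\beta(s)x,$$
for a homomorphism $\beta(s):\ker d(s)\to H_T$. This defines a symbol $\beta$.

On the homology of $\operatorname{gr}_r$ over $s$, we have $\theta i_*=1\otimes\beta(s)$, $i_*p_*=1$ and $p_*i_*=1\otimes e(s)_*$. The group $C_r(s)$ is torsion-free and not divisible by any prime, hence faithfully flat. Consequently,
$$\beta(s)\text{ induces a surjection }H(G,d(s))\to H_T\text{ with kernel }\ker e(s)_*. \tag{5}$$

We claim that $\beta$ is $O(c)$-tame. Choose $c'=O(c)$ such that $A$ and the symbol $d$ are $c'$-tame. Let $s'$ be an admissible face of $s$ disjoint from $\Gamma^{c'}_{-1}(\overline s)$. Then $d(s')=d(s)$. For $x\in\ker d(s)$, the first identity in (4) gives
$$\partial i([s]\otimes x)=i\big(\partial[s]\otimes x+A_1([s]\otimes x)\big)\pmod{F_{r-2}}.$$
Restrict to $s'$ in $\operatorname{gr}_{r-1}$ and apply $\theta$. By Lemma 11, the left side gives $\pm[s']\otimes\beta(s)x$. The term $A_1([s]\otimes x)$ has no part in $s'$, so the right side gives $\pm[s']\otimes\beta(s')x$, with the same sign. Thus $\beta(s')=\beta(s)$.

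**Step 2. A constant complex on each part.**

Choose a complex $(M_T,d_M)$ of finitely generated free groups, in degrees $0,\dots,n+1$, with $H(M_T)=H_T$.

We use two standard facts about finite complexes of finitely generated free abelian groups. Homotopy idempotents split in the homotopy category. Also, any isomorphism between the homologies of two such complexes is induced by a homotopy equivalence. By (5), there are therefore chain maps $\varphi:M_T\to(G,d(s))$ and $\psi:(G,d(s))\to M_T$ with
$$\psi\varphi\simeq1,\qquad \varphi\psi\simeq e(s),\qquad \beta(s)\varphi_*=1.$$
Choose these maps and both homotopies to depend only on $T$ and on the value $(d(s),e(s),\beta(s))$. By Lemma 12, they define $O(c)$-tame operators.

Put $E=\bigoplus_TC(T)\otimes M_T$, with differential $\nabla=\partial+d_M$. Sum over $T$ using (3), and set $f=i\varphi:E\to K$ and $g=\psi p:K\to E$. On $\operatorname{gr}$ these are chain maps, and
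$$fg\simeq iep=(ip)^2\simeq1,\qquad gf=\psi e\varphi\simeq1.$$
The homotopies are induced by $O(c)$-tame operators. Moreover,
$$\theta f_*\text{ is the identity of }\textstyle\bigoplus_TC_r(T)\otimes H_T. \tag{6}$$

**Step 3. Making the identities exact.**

We first arrange that $gf\equiv1$. Choose an $O(c)$-tame $k'$ with $1-gf\equiv[\nabla,k']$. Let $Q$ be the cone of the identity of $E$, with inclusion $\jmath:E\to Q$ and standard contraction $\kappa$. Both are constant matrices, and $Q=\jmath E\oplus\kappa\jmath E$. The formulas $\omega\jmath=[\nabla,k']$ and $\omega\kappa\jmath=k'$ define an $O(c)$-tame chain map $\omega:Q\to E$.

Put $K^+=K\oplus Q$, $f^+=(f,\jmath)$ and $g^+=g+\omega$. Write $\nabla$ also for the differential of $K^+$. Then $g^+f^+\equiv1$. The projection of $K^+$ onto $K$ is homotopic to the identity through $\kappa$. Hence, on $\operatorname{gr}$, we have $f^+g^+\simeq fg\oplus0\simeq1$. So there is an $O(c)$-tame $k$ with
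$$\Pi:=1-[\nabla,k]\equiv f^+g^+.$$
The operator $\Pi$ is a genuine chain map, and $\Pi^2\equiv\Pi$.

Consider the integer polynomial
$$\Psi(z)=\sum_{j=m+1}^{2m+1}\binom{2m+1}{j}z^j(1-z)^{2m+1-j}.$$
It is $0$ modulo $z^{m+1}$ and $1$ modulo $(1-z)^{m+1}$. Thus $\Psi^2-\Psi$ is divisible by $(z-z^2)^{m+1}$, and $\Psi-z$ by $z-z^2$. It follows that $\Theta=\Psi(\Pi)$ is an idempotent chain map with $\Theta\equiv\Pi$. Writing $1-\Psi=(1-z)\Psi_1$, we get
$$1-\Theta=[\nabla,k\Psi_1(\Pi)].$$
These operators are $O(nc)$-tame.

Since $g^+\Theta f^+\equiv1$, it is invertible, with inverse $\sum_{j=0}^m(1-g^+\Theta f^+)^j$. Put
$$f'=\Theta f^+,\qquad g'=(g^+\Theta f^+)^{-1}g^+\Theta .$$
These are $O(n^2c)$-tame, and $g'f'=1$. The operator $\Theta-f'g'$ is idempotent and $\equiv0$, so it is zero.

Therefore $\nabla'=g'\nabla f'$ is a differential on $E$ for which $f'$ and $g'$ are chain maps. The difference
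$$\nu=\nabla'-\nabla=g'(\nabla f'-f'\nabla)$$
is $O(n^2c)$-tame and $\equiv0$. Compose with the inclusion and projection between $K$ and $K^+$. We obtain a model $(E,\partial+d_M+\nu)$ of $K$ of depth $O(n^2c)$, whose map to $K$ is $\equiv f$.

**Step 4. Weights.**

By locality, a block of $\nabla'$ from $T$ to a different part vanishes unless that part is in a later layer. Hence the diagonal block at $T$ is itself a differential. Write it as
$$\partial+d_M+\nu_1+\nu_2+\cdots.$$
Split $M_T=Z\oplus L$ as a graded group, with $Z=\ker d_M$.

The chain map $E\to K$ commutes with $d^1$. By (6) and Lemma 11, the operator $\partial+\nu_1$ therefore induces $\partial$ on $C(T)\otimes H_T$. Thus $\nu_1$ maps $C(T)\otimes Z$ into $C(T)\otimes d_ML$.

Since $d_M$ is injective on $L$, there is a unique
$$u:C(T)\otimes Z\to C(T)\otimes L\qquad\text{with}\qquad d_Mu=\nu_1 .$$
A nonzero integer multiple of $u$ is a constant matrix composed with $\nu_1$. Multiplying a chain by a nonzero integer does not change its support, so $u$ is $O(n^2c)$-tame.

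Extend $u$ by zero on $C(T)\otimes L$ and sum over $T$. Then $u^2=0$. Transport the model along the automorphism $1+u$, so that its differential becomes $(1+u)\nabla'(1-u)$. The depth remains $O(n^2c)$, because
$$(1+u)\partial(1-u)=\partial-(1+u)[\partial,u].$$
The new $\nu_1$ is $\nu_1+ud_M-d_Mu$, which vanishes on $C(T)\otimes Z$. We keep the same notation for the new differential.

The square of its diagonal block is zero. The components lowering dimension by one and by two give
$$[d_M,\nu_1]=0,\qquad [d_M,\nu_2]+(\partial+\nu_1)^2=0.$$
By the first identity, $\nu_1$ takes values in $C(T)\otimes Z$. By the second, $\nu_2$ preserves $C(T)\otimes Z$.

Give weight $2j$ to the degree-$j$ part $L_j$ of $L$, and weight $2j+3$ to $Z_j$. The possible nonzero components are the following.

| Operator | Components |
|---|---|
| $d_M$ | $L_j\to Z_{j-1}$ |
| $\nu_1$ | $L_j\to Z_j$ |
| $\nu_2$ | $Z_j\to Z_{j+1}$ and $L_j\to Z_{j+1}\oplus L_{j+1}$ |
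| $\nu_r$, $r\ge3$ | $Z_j\oplus L_j\to Z_{j+r-1}\oplus L_{j+r-1}$ |

Each strictly raises weight. These weights lie between $0$ and $2n+5$. Add $(2n+6)l$ to the weights over layer $l$. Then the off-diagonal blocks also raise weight, and there are $O(n^2)$ weights in all. ∎

## 5. Proof of Theorem 2

For $a<b\le n$ and a finite family $\mathcal S$ of locally closed subsets of $I^b$, define an alphabet $\mathcal A(\mathcal S,a,b)$ recursively. If $b=a+1$, use Lemma 10. Otherwise put $m=\lfloor(a+b)/2\rfloor$. Compute by Lemma 8 a layered partition $\mathcal T$ of $I^m$ that trivializes all members of $\mathcal S$, and set
$$\mathcal A(\mathcal S,a,b)=\mathcal A(\mathcal S,m,b)\ \cup\ \{\mathcal T\}\ \cup\ \mathcal A(\mathcal T,a,m).$$

Neither recursive call uses the output of the other. There are fewer than $2n$ calls in all, and each letter results from composing at most $\lceil\log_2n\rceil+1$ SE procedures. Hence $\mathcal A(\{X\},0,n)$ is computed with cost $\delta^{n^{O(\log n)}}$. The same bound holds for the number and complexity of its letters.

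**Claim.** There is an absolute constant $C_0$ such that, if $b-a\le2^j$, every $C(S)$ with $S\in\mathcal S$ has a model over $I^a$ of depth $c_j=(C_0n^4)^{j+1}$ for the alphabet $\mathcal A(\mathcal S,a,b)$.

For $b-a=1$ this is Lemma 10. Otherwise, by induction, $C(S)$ has a model over $I^m$ of depth $c_{j-1}$. Proposition 13 replaces it by a model $(E,\partial+A,i,p,h)$ of depth $O(n^2c_{j-1})$. Its summands come from $\mathcal T$ and carry $O(n^2)$ weights, which $A$ strictly raises.

By induction again, each of these summands has a model over $I^a$ of depth $c_{j-1}$. Operators local over $I^m$ are local over $I^a$. So Lemma 9 gives a model of $(E,\partial+A)$ over $I^a$, with maps $i',p',h'$, of depth $O(n^4c_{j-1})$. The maps $ii'$, $p'p$ and $h+ih'p$ make it a model of $C(S)$ of depth $O(n^4c_{j-1})$. This proves the claim.

In particular, $C(X)$ has a model over the point $I^0$ of depth $c=n^{O(\log n)}$. Put
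$$Y_k=X\cap\Gamma^c_k(I^0),\qquad Y'_{k+1}=X\cap\Gamma^{2c}_{k+1}(I^0).$$
These sets are compact and have the required dimensions. Lemma 5 computes them with cost $\delta^{n^{O(\log n)}}$.

Every $k$-cycle $z$ in $X$ is homologous to $ipz$, which lies in $Y_k$. If $z$ lies in $Y_k$ and $z=\partial w$ in $X$, then
$$z=\partial(ipw+hz),$$
and both $ipw$ and $hz$ lie in $Y'_{k+1}$. ∎

## 6. Computing the groups

Write $Z_k(Y)$ for the group of $k$-cycles in $Y$. By Theorem 2,
$$H_k(X)\cong Z_k(Y_k)\big/\big(Z_k(Y_k)\cap\partial C_{k+1}(Y'_{k+1})\big). \tag{7}$$
Only top-dimensional chains occur on the right, so no triangulation is needed.

**Lemma 14.** Given compact $Y,Y'\subseteq I^n$ with $\dim Y\le k$ and $\dim Y'\le k+1$, an SE procedure computes $Z_k(Y)/(Z_k(Y)\cap\partial C_{k+1}(Y'))$.

*Proof.* **Sheets.** Let $B$ and $B_0$ be compact, with $\dim B\le r$ and $\dim B_0<r$. For an $r$-element set $J$ of coordinates, let $B_J$ be the set of points near which $B$ is the graph of a $C^1$ map on an open subset of $\mathbb R^J$. This condition has a bounded number of quantifier blocks and $O(n^2)$ variables.

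Order the sets $J$. The *sheets* of $(B,B_0)$ are the connected components of the sets
$$B_J\setminus\Big(B_0\cup\bigcup_{J'<J}\overline{B_{J'}}\Big),$$
oriented by the projection $\pi_J$. They are computed by (A1) and (A2). They are disjoint connected oriented manifolds, open in $B$, and they cover $B$ up to dimension less than $r$. An $r$-chain in $B$ with boundary in $B_0$ has constant multiplicity on each sheet. It is therefore an integer combination of sheets.

Let $V$ run over the $(k+1)$-dimensional sheets of $(Y',Y)$. Put $\Sigma=Y\cup\bigcup_V(\overline V\setminus V)$, and let $U$ run over the $k$-dimensional sheets of $(\Sigma,\emptyset)$. Each $\partial[V]$ is a cycle in $\Sigma$, so
$$\partial[V]=\sum_U[V:U]\,[U]$$
for some integers $[V:U]$.

**Incidence numbers.** Let $U$ be oriented by $\pi_J$. Choose $x\in U$ such that $t=\pi_J(x)$ is a regular value of $\pi_J|_V$. Then $V\cap\pi_J^{-1}(t)$ is a curve. Orient it so that its tangent, followed by lifts of the basis of $\mathbb R^J$, orients $V$.

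Choose a closed ball about $x$ that meets $\Sigma\cap\pi_J^{-1}(t)$ only in $x$, and whose boundary is transverse to the curve. Then $[V:U]$ is the number of points where the curve enters the ball, minus the number where it leaves.

To verify this, let $\lambda(x')$ be the distance from $x'$ to the point of the local graph $U$ with the same $J$-coordinates. The map $(\pi_J,\lambda)$ sends a neighbourhood of $x$ in $V\cup U$ properly to $O\times[0,r_0)$, for a small ball $O$ about $t$. It sends the local graph homeomorphically onto $O\times\{0\}$. Push-forward commutes with the boundary, so $[V:U]$ is the degree of this map, with $O\times\{0\}$ oriented as the boundary. That degree is the stated count for a small ball. The count is the same for any ball as above, since the curve has no endpoints between the two spheres.

The point and the radius are found by (A1) and (A2). The two finite sets of crossings are described and counted by the same procedures.

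**Linear algebra.** In the same way, compute the matrix of the boundaries $\partial[U]$ in terms of the $(k-1)$-dimensional sheets of $\bigcup_U(\overline U\setminus U)$. For $k=0$ this matrix is zero. Its kernel, restricted to the sheets $U\subseteq Y$, is $Z_k(Y)$. The subgroup to be factored out is the intersection of this kernel with the image of the matrix $([V:U])$. Kernels, intersections and quotients of integer lattices are computable in polynomial time [14]. ∎

**Proof of Theorem 1.** Homogenize the polynomials and add the condition $X_0>0$. This gives a subset of the sphere $\mathbb S^n\subset I^{n+1}$ homeomorphic to $W=W(P,\Phi)$. Write it as a union of sign sets in the sphere, by listing these and evaluating $\Phi$ on each. This is the only use of $\Phi$.

We use the theorem of Gabrielov and Vorobjov [13, Theorem 1.10]; see also [11, Theorem 2.4]. For $j=1,\dots,n+2$, replace the conditions $f=0$, $f>0$ and $f<0$ by
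$$|f|\le\varepsilon_{2j-1},\qquad f\ge\varepsilon_{2j},\qquad f\le-\varepsilon_{2j}.$$
Let $X_\varepsilon\subseteq\mathbb S^n$ be the union of the resulting $n+2$ compact sets. The theorem states that $H_k(X_\varepsilon)\cong H_k(W)$ for $k\le n$ and $\varepsilon_1\ll\dots\ll\varepsilon_{2n+4}\ll1$.

To find suitable values, apply Lemma 7 to the compact set
$$\{(\varepsilon,x)\in I^{2n+4}\times I^{n+1}:x\in X_\varepsilon\}.$$
This gives a family $\mathcal Q\subset\mathbb R[\varepsilon]$. Choose $\eta\le1/2$ so that, for every nonzero $Q\in\mathcal Q$, the absolute value of its first nonzero coefficient is at least $2\eta$ times the sum of the absolute values of all its coefficients. By the proof of Lemma 4, the connected set $\Omega_\eta$ lies in one sign set of $\mathcal Q$.

Hence the integral cohomology of $X_\varepsilon$, and therefore its homology, is the same for all $\varepsilon\in\Omega_\eta$. This set contains points satisfying the Gabrielov–Vorobjov condition. So we may use the explicit point
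$$\varepsilon_{2n+4}=\eta,\qquad\varepsilon_j=\varepsilon_{j+1}^{\mu},$$
where $\mu$ exceeds the degrees in $\mathcal Q$. This reduction is SE.

Apply Theorem 2 to $X_\varepsilon$, and compute (7) for $k\le n$ by Lemma 14. The higher homology of $W$ vanishes. The total cost is $\operatorname{size}(\Phi)(2qD)^{n^{O(\log n)}}$.

On integer inputs, $\eta$ may be taken to be a ratio of computed integers. Each procedure used multiplies bit lengths by a factor of the same form as its cost bound. All bit lengths are therefore at most $\tau(2qD)^{n^{O(\log n)}}$, which gives the bit bound. ∎

**Proof of Corollary 3.** Interleave the algorithm of Theorem 1 with that of [11], and stop when either one stops.

For the last assertion, let $n^{C_1\log n}$ bound the exponent in Theorem 1. Suppose $D\ge D_0=\lceil4C_1\log n\rceil$. For all large $n$,
$$N\ge\binom{n+D_0}{D_0}\ge(n/D_0)^{D_0}\ge n^{2C_1\log n}.$$
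So the exponent is $O(\sqrt N)$, and this also holds when $n$ is bounded. Since $q,D\le N$, the cost on every input is at most
$$\operatorname{size}(\Phi)\,2^{O(\sqrt N\log N)}\le2^{O(\operatorname{size}(P,\Phi))}.\qquad∎$$
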